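\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sK}{\mathcal{K}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Sums of six squares and reciprocity laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11E25 (primary), 11G35, 14F22, 14P05 (secondary)}
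\keywords{Sums of squares, Pythagoras number, conic bundles, real algebraic curves}

\begin{abstract}
Let $k$ be a real number field of even degree. We give a necessary and sufficient condition for a rational function in two variables over $k$ to be a sum of six squares. We deduce that the Pythagoras number of $k(x,y)$ is equal to $7$.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Sums of squares over number fields}
The Pythagoras number $p(F)$ of a field $F$ is the least $n$ such that $n$ terms suffice to write any sum of squares in $F$. Let $k$ be a number field that is real, i.e.\ that has a real place. Siegel proved that $p(k)$ is $3$ or $4$, and the work of Pourchet \cite{Pourchet} shows that $p(k(x))=p(k)+1$. In both cases, local conditions decide which elements require the maximal number of squares.

Less is known in two variables. A theorem of Cassels \cite{Cassels} gives the lower bound $p(k(x,y))\geq p(k(x))+1$, which is $5$ or $6$, and Colliot-Th\'el\`ene \cite{CT} deduced the upper bound $8$ from Kato's local-global principle (see also \cite{CTJ}). The optimality of the bound $8$ in transcendence degree $2$ is recorded as an open problem in \cite[\S1.1]{Benoist5}, where the case of transcendence degree $1$ is settled. It is closely related to questions of Jannsen and Sujatha \cite{JS}. We compute $p(k(x,y))$ when $[k:\Q]$ is even.

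\begin{thm}\label{seven}
If $k$ is a real number field of even degree, then $p(k(x,y))=7$.
\end{thm}

For $k=\Q(\sqrt2)$, the fields $k$, $k(x)$ and $k(x,y)$ therefore have Pythagoras numbers $3$, $4$ and $7$. Over this field, seven squares are needed for the polynomial:
\begin{equation}\label{example}
t\,(\sqrt2\,t^2-1),\quad\text{where } t=(1+2\sqrt2)(x^2+y^2+8).
\end{equation}

\subsection{Sums of six squares}\label{introsix}
Theorem \ref{seven} is a consequence of a complete description of the sums of six squares. Let $f\in k(x,y)^*$ be nonnegative at all real places of $k$. Blow up $\bP^2_k$ until the union $\Delta$ of the curves along which $f$ has odd order is smooth, and let $\varepsilon(f)\in\Z/2$ be the parity of the number of geometric components of $\Delta$ that have even genus. As $\Delta$ has no real points, the components created by further blow-ups come in conjugate pairs, so that $\varepsilon(f)$ only depends on $f$. Our main result is the following.

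\begin{thm}\label{six}
Let $k$ be a real number field of even degree, and let $f\in k(x,y)^*$ be nonnegative at all real places. The following assertions are equivalent:
\begin{enumerate}[(i)]
\item $f$ is a sum of six squares in $k(x,y)$.
\item Either $\varepsilon(f)=0$, or there exist an extension $l/k$ of odd degree and a point $o\in l^2$, at which $f$ is defined and nonzero, such that $-f(o)$ is a sum of two squares in every nonarchimedean completion of $l$.
\end{enumerate}
\end{thm}

In particular, every nonnegative $f$ has a nonzero constant multiple that is a sum of six squares. Over $\Q(\sqrt2)$, every nonnegative polynomial with constant term $1$ is a sum of six squares.

The hypothesis on $[k:\Q]$ enters through the fact that $k$ has an even number of real places. We do not treat number fields of odd degree.

\subsection{Strategy of the proof}
To write $f$ as a sum of six squares, it suffices to find a negative function that is a sum of two squares on $\Delta$, and along whose divisor the quaternion algebra $(-1,-f)$ splits (Lemma \ref{criterion}). This is easy if $f$ is replaced by $af$ for a totally negative constant $a$. We let $a$ vary, and construct a smooth variety $V$ parametrizing curves on which $(-1,-af)$ splits. The easy case provides a rational point of $V$, and at each real place we join it by a path to the divisor $\{a=0\}$.

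Section \ref{sec1} turns such paths into a zero-cycle on whose support $a$ is a sum of two squares. The use of Dirichlet's theorem and of the reciprocity law in this step follows Salberger \cite{Salberger}. The variety $V$ and the paths are constructed in Section \ref{sec2}, using theorems of Witt \cite{Witt} on real curves. In Section \ref{sec3}, we prove that condition (ii) is necessary by relating it to a Brauer--Manin obstruction. Theorem \ref{seven} is deduced in Section \ref{sec4}.

\subsection{Conventions}\label{conv}
From now on, $k$ is a real number field of even degree and $K:=k(x,y)$. If $S$ is a scheme or a field over $k$, we let $S[i]$ be its base change to $k(i)$, we denote conjugation by a bar, and we write $N$ for the norm from $S[i]$ to $S$. An element $u$ of a field $F$ is called a \emph{norm} if it is a nonzero sum of two squares, i.e.\ if the class $[u]:=(-1,u)\in\Br(F)$ vanishes. A section of the square of a line bundle has a well-defined sign at each real point.

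The quaternion algebra over $k$ that ramifies exactly at the real places is split by $k(i)$. We may thus fix $a_0\in k^*$ that is negative at all real places and a norm at all finite places.

We will use twice the following theorem of Moret-Bailly \cite[Th\'eor\`eme 1.3]{MB}: a smooth geometrically irreducible variety over a number field that has local points at each place of a finite set has a point over a finite extension in which these places split completely.

\section{Moving a rational point along real paths}\label{sec1}

This section contains the arithmetic part of our construction.

\begin{prop}\label{moving}
Let $V$ be a smooth quasi-projective variety over $k$ and let $a:V\to\A^1_k$ be a smooth morphism. Let $p_0\in V(k)$ be such that $a(p_0)=a_0$, and let $w\in V$ be a closed point with $a(w)=0$. Suppose given, for each real place $v$, a point $w_v\in V(k_v)$ above $w$, a neighbourhood $O_v$ of $w_v$, and a path in $V(k_v)$ from $p_0$ to $w_v$ on which $a<0$ except at $w_v$.

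Then there exist a smooth connected curve $U\subset V$ containing $p_0$, with smooth compactification $T$, and $\theta\in k(T)^*$ equal to $1$ on $T\setminus U$, such that $\dv(\theta)=z-p_0$, where each point $\tau$ in the support of $z$ satisfies:
\begin{enumerate}[(i)]
\item $a(\tau)$ is a norm in $k(\tau)$,
\item for each real place $v$, the $k_v$-points above $\tau$ lie in $O_v$.
\end{enumerate}
\end{prop}

The proof occupies \S\ref{arcs} and \S\ref{dirichlet}.

\subsection{Algebraic arcs}\label{arcs}
Replace $V$ with an affine open subset containing $w$ and all real points. We may assume that $V$ is connected, of dimension $d$, and that the paths are smoothly embedded arcs transverse to $\{a=0\}$. Extend them slightly at both ends. The normal bundle of an arc is trivial, so each arc is cut out transversally in a small neighbourhood by $d-1$ smooth functions.

By the Weierstrass theorem and weak approximation, we may approximate these functions in the $C^1$ topology, at all real places at once, by $d-1$ elements of $\sO(V)$ vanishing at $p_0$ and $w$. Let $U$ be the connected component containing $p_0$ of the smooth locus of their zero scheme. Then $U(k_v)$ contains an arc $I_v$ that starts at $p_0$, passes through $w_v$, and ends at a point $e_v\in O_v$ with $a(e_v)>0$. The only zero of $a$ on $I_v$ is $w_v$.

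Let $Y\subset T$ be a finite set of closed points that contains $T\setminus U$, the zeros of $a$ and at least one point other than $w$, and that meets $I_v$ only in $w_v$. Let $\Lambda\in T\setminus Y$ be a closed point whose residue field contains $i$, and set $L_m:=H^0(T,\sO(p_0+m\Lambda))$. Choose a finite set $S$ of finite places, containing the dyadic ones, outside of which $T$ has a smooth projective model $\mathcal T$ with the following properties: the closures of $p_0$, of $\Lambda$ and of the points of $Y$ are \'etale and pairwise disjoint, and $a$ is invertible away from the closure of $Y$.

\subsection{Construction of $\theta$}\label{dirichlet}
By Dirichlet's theorem, there is an integer $t$ of $k(w)$ that generates a prime ideal $\mathfrak q$, that is as close to $1$ as we wish at the places above $S$, and that is negative exactly at the real places of $k(w)$ defined by the $w_v$. The number of these real places is even. The reciprocity law applied to $[t]$ therefore shows that $\mathfrak q$ splits in $k(w)(i)$.

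Let $A_m\subset L_m$ be the affine subspace of functions equal to $t$ at $w$ and to $1$ on $Y\setminus\{w\}$. We construct local points of $A_m$, for $m$ large.

Let $v\in S$. Fix $m_0$, independently of $t$, such that $L_{m_0}\to\sO(Y)$ is onto. There is $\theta_v\in A_{m_0}(k_v)$ close to the constant function $1$. By Krasner's lemma, its zero divisor as a section of $\sO(p_0+m\Lambda)$, for any $m\geq m_0$, consists of a simple $k_v$-point close to $p_0$ and of points whose residue fields contain $i$. The function $a$ is a norm at all of these points. The same holds for all sections close enough to $\theta_v$.

Let $v$ be real. The signs of $t$ allow us to find a smooth section of $\sO(p_0)$ over $T(k_v)$ whose only zero is a simple zero at $e_v$, and that takes the required values at the real points of $Y$: viewed as a function, it is negative exactly on the interior of $I_v$. Weierstrass approximation with interpolation on the affine curve $T\setminus\Lambda$ yields, for $m$ large, a section $\theta_v\in A_m(k_v)$ whose only real zero is simple and close to $e_v$.

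At the finite places outside $S$, the space $A_m$ has integral points for $m$ large, by the Riemann--Roch theorem on the fibres of $\mathcal T$.

Fix a finite place $v_0\notin S$ that splits in $k(i)$. By strong approximation, there is $\theta\in A_m(k)$ that is close to $\theta_v$ for $v$ real or in $S$, and integral outside $S\cup\{v_0\}$. Write $\dv(\theta)=z-p_0$. Assertion (ii) holds by construction, and (i) is clear if $\tau=\Lambda$.

Let $\tau$ be a zero of $\theta$. Then $a(\tau)$ is a norm at the archimedean places of $k(\tau)$ and at those above $S\cup\{v_0\}$. At any other place, either $a(\tau)$ is a unit, hence a norm, or $\tau$ specializes to a point of the closure of $Y$. In the second case, $\theta$ vanishes at this point, which must then be $\mathfrak q$, and the completion of $k(\tau)$ contains $i$. By the Hasse norm theorem, $a(\tau)$ is a norm. This proves Proposition \ref{moving}.\qed

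\section{Constructing sums of six squares}\label{sec2}

In this section, we prove that (ii) implies (i) in Theorem \ref{six}. After giving a criterion in \S\ref{parcriterion}, we construct in \S\ref{family}--\ref{lifting} data to which Proposition \ref{moving} applies. We conclude in \S\ref{conclusion}.

\subsection{A criterion}\label{parcriterion}
Let $X\to\bP^2_k$ be a composition of blow-ups, with centres outside the locus where $f$ is invertible, such that the curve $\Delta\subset X$ of \S\ref{introsix} is smooth. Let $\Delta_j$ be its components. We use additive notation for line bundles on $X$. There is a line bundle $M$ and a section $\varphi\in H^0(X,2M)$ with divisor $\Delta$ such that $\varphi/f$ is the square of a rational section of $M$. Since $f$ does not change sign, $\Delta$ has no real points and $\varphi$ is positive at all real points. By the Riemann--Roch theorem:
\begin{equation}\label{parity}
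\varepsilon(f)\equiv\chi(\sO_\Delta)=-M\cdot(2M+K_X)\equiv M^2\pmod 2.
\end{equation}

\begin{lem}\label{criterion}
Let $g\in K^*$ be nonpositive at all real places and generically invertible along $\Delta$. Assume that $[g]$ vanishes in $\Br(k(\Delta_j))$ for all $j$, and that $[-f]$ vanishes in $\Br(k(C))$ for all integral curves $C\subset X$ with $\ord_C(g)$ odd. Then $f$ is a sum of six squares in $K$.
\end{lem}

\begin{proof}
The symbol $(-1,-f,g)\in H^3(K,\Z/2)$ has no residues on $X$, so it comes from $H^3(k,\Z/2)$. This group injects into the sum of its real localizations, and our symbol is nonzero at each of them. It is therefore equal to $(-1,-1,-1)$. A $3$-fold Pfister form is determined by its symbol (see \cite{MS} and \cite[Chapter X]{Lam}), so that $\langle1,1,f,f\rangle\otimes\langle1,-g\rangle\simeq 8\langle1\rangle$. By Witt cancellation, $6\langle1\rangle$ represents $f$.
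\end{proof}

Assume that (ii) holds. By Springer's theorem, we may replace $k$ with an extension of odd degree. If $\varepsilon(f)=1$, we thus obtain a point $o\in X(k)\setminus\Delta$ such that $-a_0f(o)$ is a norm at all places, hence a norm in $k$, and we set $\Sigma:=\{o\}$. If $\varepsilon(f)=0$, we set $\Sigma:=\varnothing$. We may assume that $\Delta\neq\varnothing$, as $f$ is otherwise a sum of four squares.

\subsection{A family of conic bundles over curves}\label{family}
Let $H$ be a large even multiple of a very ample line bundle on $X$. Consider the affine space over $k$ of triples $(a,F_1,F_2)$, where $a$ is a scalar, $F_1\in H^0(X[i],H)$ and $F_2\in H^0(X,2H)$. To such a triple, we associate:
\begin{equation}\label{defG}
G:=-N(F_1)-aF_2\quad\text{and}\quad C:=\{G=0\}\subset X.
\end{equation}
We restrict to the open subset where $C$ is a curve transverse to $\Delta$, and where $a$, $F_1$, $\overline F_1$ and $F_2$ have no common zero. Let $B$ be the finite \'etale cover of this open subset that parametrizes square roots of $-1$ in $\sO(C\cap\Delta)$. Such a square root amounts to a divisor $Z$ on $C[i]$ with $N(Z)=C\cap\Delta$. Let $\sC\to B$ be the universal curve.

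The subscheme $D:=\{a=F_1=0\}$ of $\sC[i]$ is defined by $a$ where $\overline F_1\neq0$, and by $F_1$ where $F_2\neq0$. It is thus a Cartier divisor, and $N(D)=\dv(a)$. Consequently, $-a\varphi$ trivializes the norm of the line bundle $M(-Z-D)$ on $\sC[i]$. The equation:
\[N(h)=-a\varphi\,u^2,\]
where $h$ belongs to $M(-Z-D)$ and $u$ to $\sO_{\sC}$, defines a smooth conic bundle $\sS\to\sC$. Its Brauer class is $[-af]$ away from $\Delta$ and $\{a=0\}$.

The \emph{degree} of a section of $\sS$ over a fibre $\sC_b$ is the degree of its normal bundle, and we say that the section is \emph{unobstructed} if this line bundle has no $H^1$. Unobstructed sections of degree $n$ are parametrized by a quasi-projective scheme $V_n$ that is smooth over $B$. In particular, $a:V_n\to\A^1_k$ is smooth.

\subsection{Two special members}\label{special}
We first construct a rational point $b_0\in B(k)$. For $v$ real, $X(k_v)$ is a connected nonorientable surface. Complex line bundles on it are classified by $H^2(X(k_v),\Z)=\Z/2$, and the class of the complexification of $H-M$ is $M^2$ modulo $2$. By (\ref{parity}), this bundle has a smooth section that vanishes transversally, exactly on $\Sigma$. If $H$ is large, the Weierstrass theorem and weak approximation provide $R\in H^0(X[i],H-M)$ with this property at all real places.

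Let $P\in H^0(X[i],H)$ be general among the sections vanishing to order $2$ on $\Sigma$. The curve $\{N(P)=0\}$ is then transverse to $\Delta$. It meets $\{\varphi N(R)=0\}$ in finitely many points, and is smooth at those that are not in $\Sigma$. Set:
\begin{equation}\label{G0}
G_0:=N(P)+a_0\varphi N(R).
\end{equation}
After multiplying $P$ by a small general rational number, $G_0$ is negative at all real points outside $\Sigma$, and Bertini's theorem shows that $\{G_0=0\}$ is smooth outside $\Sigma$. It has a node at the point of $\Sigma$, if any. We let $b_0$ be given by $(a_0,0,-G_0/a_0)$ and $Z=\dv(P|_\Delta)$.

We now construct a point of $B$ at which $a=0$. By \S\ref{conv}, there are a finite extension $\kappa/k$ in which the real places split completely, and an effective divisor $E$ on $\Delta_\kappa[i]$, disjoint from $\overline E$, that has degree $1$ on the geometric components of even genus and degree $0$ on the others. For each real place $v$, fix a $k$-embedding $\kappa\subset k_v$.

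As $H$ is even and large, the Weierstrass theorem provides $F_1\in H^0(X_\kappa[i],H)$ vanishing on $E$, without zeros on any of the $X(k_v)$. Perturbing it, we may assume that $\{F_1=0\}$ and $\{\overline F_1=0\}$ are smooth and transverse, and that their union is transverse to $\Delta$. Choose $F_2$ not vanishing on their intersection. We let $b_1\in B(\kappa)$ be given by $(0,F_1,F_2)$ and:
\[Z=\dv(F_1|_\Delta)-E+\overline E.\]
Let $b_v\in B(k_v)$ be its image. The role of $E$ is to make the next lemma true.

\subsection{Real paths}\label{paths}

\begin{lem}\label{path}
For each real place $v$, there is a path in $B(k_v)$ from $b_0$ to $b_v$ at whose interior points $a<0$ and the curve $C$ is smooth without real points.
\end{lem}

\begin{proof}
We work over $k_v=\R$. A smooth projective geometrically connected real curve of genus $\gamma$ without real points carries quaternionic line bundles of all degrees congruent to $\gamma-1$ modulo $2$ (\cite{Witt}, see \cite[\S2]{GH} and \cite[\S4]{BHH}). A disjoint union of two conjugate curves carries quaternionic line bundles of any bidegree $(d,d)$. Hence there is a line bundle $\sK$ on $\Delta_\C$ with a trivialization $j$ of $\overline\sK\otimes\sK^{-1}$ such that $N(j)=-1$, and such that $\sN_1:=\sK(E)$ has degree $0$ on every component.

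Choose a path $(\sN_r)_{r\in[0,1]}$ in $\Pic^0(\Delta_\C)$ from the trivial bundle to $\sN_1$. The line bundles $\sL_r:=H|_\Delta\otimes\overline\sN_r\otimes\sN_r^{-1}$ are very ample, and $N(\sL_r)=2H|_\Delta$. Consider the sections $s_0:=P|_\Delta$ of $\sL_0$ and $s_1:=j\cdot F_1|_\Delta\cdot 1_{\overline E}/1_E$ of $\sL_1$. They satisfy $N(s_0)=G_0|_\Delta$ and $N(s_1)=-N(F_1)|_\Delta$. The sections of $\sL_r$ that have a multiple zero or two conjugate zeros form a subset of real codimension $\geq2$. We may therefore join $s_0$ to $s_1$ by sections $s_r$ of $\sL_r$ such that $N(s_r)$ has simple zeros.

As $H$ is large, $N(s_r)$ lifts to a continuous family $G_r\in H^0(X_\R,2H)$ going from $G_0$ to $-N(F_1)$. Let $q\in H^0(X_\R,2H-2M)$ be positive on $X(\R)$. Subtracting $c(r)\varphi q$, for an appropriate continuous function $c$ that vanishes at $0$ and $1$, we may assume that $G_r<0$ on $X(\R)$ for $r>0$.

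Where $a\neq0$, one can use $(a,F_1,G)$ as coordinates in (\ref{defG}). The pairs $(G_r,\dv(s_r))$ thus give rise to a path in $B(\R)$, on which $a<0$, from $b_0$ to a point above $(\alpha,F_1,0)$, with $\alpha<0$ as small as we wish. We continue it above the segments leading to $(\alpha,F_1,F_2)$ and then to $(0,F_1,F_2)$. This path ends at $b_v$, and its interior lies in the open set where $a<0$ and $G<0$ on $X(\R)$.

On this open set, a singular curve $C$ has at least two singular points, exchanged by conjugation, and this only happens in codimension $\geq2$ (an argument that goes back to Hilbert, see \cite[Proposition 3.5]{Benoist3}). A perturbation of the interior of the path avoids these curves.
\end{proof}

\subsection{Lifting the paths}\label{lifting}
We will use two remarks about a smooth conic bundle over a connected nodal projective curve $C$ in characteristic $0$.

First, if it has a section, it is the bundle of lines of a rank $2$ vector bundle $\sE$. Its sections then correspond to the nowhere vanishing sections of $\sE\otimes\sL$ up to scalars, for $\sL\in\Pic(C)$, and have normal bundle $\det(\sE)\otimes\sL^{\otimes2}$. If $\sL$ is sufficiently ample, such sections exist, are unobstructed, and may be given prescribed values at finitely many points.

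Second, it has a section as soon as its generic fibres and its fibres above the nodes have rational points. Indeed, the first remark provides a section over the normalization that descends to $C$.

\begin{prop}\label{lift}
For an appropriate $n$, there exist $p_0\in V_n(k)$ above $b_0$, a closed point $w\in V_n$, and for each real place $v$, a point $w_v\in V_n(k_v)$ above both $w$ and $b_v$, that is joined to $p_0$ by a path on which $a<0$ except at $w_v$.
\end{prop}

\begin{proof}
On $\sC_{b_0}$, one has $N(P/R)=-a_0\varphi$, and the fibre of $\sS$ above the node, if there is one, has a rational point by the choice of $o$. There are thus unobstructed sections over $\sC_{b_0}$ of arbitrarily large degree that are defined over $k$.

Fix a real place $v$ and a path as in Lemma \ref{path}. At its points other than $b_0$, the curve has no real points. The function fields of its components have trivial Brauer group by the theorems of Tsen and Witt \cite{Witt}, and its nodes have residue field $\C$. Every point of the path therefore carries an unobstructed real section. Such a section deforms to nearby points. By compactness, every point of the path carries a section whose degree belongs to a fixed finite set.

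At an interior point $b$, all line bundles on $\sC_b$ have even degree, so the degrees of all real sections are congruent modulo $4$. By deformation, this congruence class does not depend on $b$, and it contains the degrees of the unobstructed real sections at $b_0$ and at $b_v$. Let $n$ belong to this class. We claim that, if $n$ is large:
\begin{enumerate}[(a)]
\item the fibre of $V_n(k_v)$ above every interior point $b$ is nonempty and connected,
\item the variety $V'$ over $\kappa$ of sections over $\sC_{b_1}$ that have degree $n/2$ on both geometric components is geometrically irreducible, and has a $k_v$-point.
\end{enumerate}

In (a), the curve $\sC_b$ has fixed genus, and $\sE$ may be chosen to be an extension of a line bundle of bounded degree by $\sO$. The relevant line bundles $\sL$ have a fixed large even degree. They form a connected family, being norms of line bundles on the complexification. For $n$ large independently of $b$, the bundle $\sE\otimes\sL$ has no $H^1$ and its sections separate pairs of points. Its real sections that vanish somewhere, necessarily at two conjugate points, then have codimension $\geq2$. This proves (a).

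Geometrically, $V'$ is an open subset of a projective bundle over a connected component of the Picard scheme of $\sC_{b_1}$. A real section has the same degree on the two components, and twisting by a real line bundle of bidegree $(m,m)$ adds $4m$ to its degree. This proves (b).

Choose a section $p_0$ over $\sC_{b_0}$, defined over $k$ and unobstructed, whose degree $n$ is large enough for all $v$. By (b) and \S\ref{conv}, $V'$ has a closed point above which there is a $k_v$-point $w_v$ for every $v$. Let $w$ be its image in $V_n$. By (a), the preimage in $V_n(k_v)$ of the interior of the path is path-connected. As $V_n\to B$ is smooth, it admits local sections through $p_0$ and through $w_v$, which yields the required paths.
\end{proof}

\subsection{End of the construction}\label{conclusion}

\begin{proof}[Proof of (ii)$\implies$(i) in Theorem \ref{six}]
Apply Proposition \ref{moving} to the data of Proposition \ref{lift}, taking for $O_v$ the open set where $G<0$ on $X(k_v)$. We obtain $U\subset T$, $\theta$, and a zero-cycle $z=\sum n_\tau\tau$ of degree $1$. Let $\sigma$ be a rational section of $H$ that is generically invertible along $\Delta$, and let $G_\tau$ be the section (\ref{defG}) associated with $\tau$. We check that:
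\[g:=\prod_\tau N_{k(\tau)/k}(G_\tau/\sigma^2)^{n_\tau}\in K^*\]
satisfies the hypotheses of Lemma \ref{criterion}.

At a real place, the sum of the multiplicities of the real points of $z$ is odd, and $G_\tau$ is negative for each of them. Hence $g$ is nonpositive.

If $\ord_C(g)$ is odd, some component of some curve $\sC_\tau$ has odd degree over $C$. On this component, $[-a(\tau)f]=0$ because $\sS$ has a section, and $[a(\tau)]=0$. So $[-f]$ vanishes on it, and also on $C$.

Finally, view the restriction of $G/\sigma^2$ to $\Delta_j\times U$ as a rational function $\psi$ on the curve $T_{k(\Delta_j)}$. Its divisor is disjoint from that of $\theta$, and Weil reciprocity gives:
\[\frac{g}{G_0/\sigma^2}\Big|_{\Delta_j}=\prod_{\eta}N_{k(\eta)/k(\Delta_j)}(\theta(\eta))^{\ord_\eta(\psi)},\]
where $\eta$ runs over the zeros and poles of $\psi$. If $\eta$ lies above $T\setminus U$, then $\theta(\eta)=1$. Otherwise, $\eta$ is a point of $\sC\cap(\Delta\times U)$, so $k(\eta)$ contains a square root of $-1$ by the definition of $B$. The right-hand side is thus a norm. So is $(G_0/\sigma^2)|_{\Delta_j}$ by (\ref{G0}), and we conclude that $[g]$ vanishes in $\Br(k(\Delta_j))$.
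\end{proof}

\section{The reciprocity obstruction}\label{sec3}

We now prove that (i) implies (ii) in Theorem \ref{six}, keeping the notation $X$ and $\Delta$ of \S\ref{parcriterion}. Let $W$ and $W_0$ be smooth projective threefolds over $X$ whose generic fibres are the conics $u_1^2+u_2^2=-f$ and $u_1^2+u_2^2=-a_0f$. Let $Q\subset\bP^4_k$ be the quadric defined by the sum of five squares. Recall that $\Br(Q)=\Br(k)$, and that the same holds over any extension of $k$.

\subsection{Brauer classes}
Let $\mathcal G$ be the group of those $g\in K^*$ that are nonnegative at all real places, and such that $[g]\in\Br(X\setminus\Delta)$. It contains $f$. For $g\in\mathcal G$, let $\varepsilon_g\in\Z/2$ be the sum of the $\chi(\sO_{\Delta_j})$ over the components along which $g$ has odd order. One has $\varepsilon_f=\varepsilon(f)$.

\begin{lem}\label{brauer}
The classes $[g]$, for $g\in\mathcal G$, belong to $\Br(W)$ and to $\Br(W_0)$. Together with $\Br(k)$, they generate $\Br(W_0)$.
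\end{lem}

\begin{proof}
The $\Delta_j$ are disjoint, so one of $[g]$ and $[fg]$ is unramified near any given point of $X$. Since $[f]$ becomes constant on $W$ and on $W_0$, the first assertion follows.

As the generic fibre of $W_0\to X$ is a conic, any element of $\Br(W_0)$ comes from a class $\beta\in\Br(K)$. The fibres above codimension $1$ points of $X$ may be chosen to be smooth conics away from $\Delta$, and pairs of lines defined over $k(\Delta_j)[i]$ along $\Delta_j$. It follows that $\beta\in\Br(X\setminus\Delta)$, and that $\beta$ is unramified on $X[i]$, hence constant there. Subtracting a constant, we may assume that $\beta$ vanishes at some point of $(X\setminus\Delta)(k)$. Then $\beta$ is split by $K(i)$, so $\beta=[g]$ for some $g$. It vanishes on the connected spaces $X(k_v)$, so $g$ is nonnegative.
\end{proof}

\subsection{A computation over the reals}
We will use the following remark twice. Let $Y$ and $Y'$ be varieties of the same dimension, and let $Y\times\A^s\dashrightarrow Y'$ be dominant on a general fibre $\{y\}\times\A^s$. Then its restriction to the graph of an appropriate rational map $Y\dashrightarrow\A^s$ is dominant, as one sees by choosing a map with a general $1$-jet.

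\begin{lem}\label{real}
Extend the scalars to $k_v=\R$, for a real place $v$. If $\pi:W\dashrightarrow Q$ is dominant and $g\in\mathcal G$, then $\cores_\pi[g]=\varepsilon_g\,[-1]$ in $\Br(Q)$. In particular, $\deg(\pi)\equiv\varepsilon(f)\pmod2$.
\end{lem}

\begin{proof}
The last assertion is the case $g=f$, because $[f]=[-1]$ on $W$.

We first show that $\cores_\pi[g]$ does not depend on $\pi$. To compare two maps, we blow up $W$ so that both are morphisms. The \'etale cohomology modulo $2$ of a real variety without real points is that of the quotient of its complex locus by conjugation. Let $\omega$ be the class of $-1$ in degree $1$. For $Q$, the quotient is the Grassmannian of planes in $\R^5$. Its $H^2$ has basis $\omega^2=w_1^2$ and the hyperplane class $w_2$, and Schubert calculus gives $w_1^6\neq0$ and $w_1^4w_2=0$. If $c\in H^2(W,\Z/2)$ lifts $[g]$, the class $\cores_\pi[g]\in\Br(Q)=\Z/2$ is thus equal to $\int_Q\omega^4\pi_*c=\int_W\omega^4c$, which is independent of $\pi$.

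We now choose a convenient $\pi$. By Hilbert's theorem \cite{Hilbert}, $f$ is a sum of four squares in $\R(X)$, so that $f=N(u)(1+N(\xi))$ with $u,\xi\in\C(X)$. The quadric of representations of $f$ as a sum of four squares is rational, and the above remark allows us to assume that the map $\xi:X\dashrightarrow\A^2_\R\subset\bP^2_\R$ given by the real and imaginary parts of $\xi$ is dominant. Let $\Gamma\subset\bP^2_\R$ be the conic $\{1+N(\xi)=0\}$. The quadric $Q$ is birational to the conic bundle $u_1^2+u_2^2=-1-N(\xi)$ over $\bP^2_\R$, and $W$ to its pull-back by $\xi$. For the resulting map $\pi$, the class $\cores_\pi[g]$ is the pull-back of $\cores_\xi[g]$.

Let $\nu$ be a divisorial valuation of $\R(X)$ at which $[g]$ ramifies. Its residue field does not contain $\C$, so its centre on $X$ is not a closed point of $\Delta$. These valuations are therefore exactly the geometrically irreducible components $\Delta_\nu$ of $\Delta_\R$ along which $g$ has odd order. The class $[f]=[1+N(\xi)]$ also ramifies at $\nu$, so the centre of $\nu$ on $\bP^2_\R$ lies on $\Gamma$. As it cannot be a closed point, $\Delta_\nu$ dominates $\Gamma$. The degree of $\Delta_\nu\to\Gamma$ has the parity of $\chi(\sO_{\Delta_\nu})$, because $\chi(\sO_\Gamma)=1$ and vector bundles on $\Gamma$ have even degree. The sum of these degrees is thus $\varepsilon_g$ modulo $2$.

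It follows that $\cores_\xi[g]-\varepsilon_g[1+N(\xi)]$ is unramified on $\bP^2_\R$. It vanishes at real points since $g$ is nonnegative, hence it is zero. As $[1+N(\xi)]=[-1]$ on $Q$, the lemma is proven.
\end{proof}

\subsection{Zero-cycles of odd degree}
Let $Y$ be a smooth projective variety over a number field, with a morphism to a projective space whose generic fibre is a smooth conic. If $Y$ has a family of local zero-cycles of degree $1$ that is orthogonal to $\Br(Y)$, it has a zero-cycle of degree $1$. This is due to Salberger \cite{Salberger} over $\bP^1$, and is a particular case of \cite[Theorem 1.3]{HW} in general.

\begin{proof}[Proof of (i)$\implies$(ii) in Theorem \ref{six}]
Assume that $f$ is a sum of six squares and that $\varepsilon(f)=1$. The Pfister form $8\langle1\rangle$ is isotropic over $k(W)$, hence hyperbolic. The quadric $Q$ thus has a $k(W)$-point and is rational over $k(W)$, so there is a dominant map $\pi:W\dashrightarrow Q$. Its degree $d$ is odd by Lemma \ref{real}.

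If $v$ is finite, $Q(k_v)$ is Zariski-dense. Let $z_v$ be the fibre of $\pi$ above a general $k_v$-point. Since $a_0$ is a norm at $v$, the varieties $W$ and $W_0$ are birational over $X_{k_v}$, and we may view $z_v$ as a zero-cycle of degree $d$ on $W_0$. If $v$ is archimedean, let $z_v$ be $d$ times a point of $W_0(k_v)$. Such a point exists because $a_0$ is totally negative.

Let $g\in\mathcal G$ and $\beta:=\cores_\pi[g]\in\Br(Q)=\Br(k)$. At a finite place $v$, the pairing of $[g]$ with $z_v$ is the local invariant of $\beta$. At an archimedean place, it is zero. By Lemma \ref{real}, $\beta$ has the same invariant at all real places, and their number is even. The reciprocity law for $\beta$ now shows that $(z_v)$ is orthogonal to $[g]$. By Lemma \ref{brauer}, it is orthogonal to $\Br(W_0)$.

Subtracting a multiple of a global zero-cycle of degree $2$, we may assume that the $z_v$ have degree $1$. So $W_0$ has a zero-cycle of degree $1$, which we can move into any dense open subset. We obtain an extension $l/k$ of odd degree and a point $o\in l^2$ such that $-a_0f(o)$ is a norm in $l$. Then $-f(o)$ is a norm at all finite places of $l$.
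\end{proof}

\section{The Pythagoras number}\label{sec4}

Theorem \ref{seven} is the combination of the next two propositions.

\begin{prop}
If $f\in K^*$ is nonnegative at all real places, it is a sum of seven squares in $K$.
\end{prop}

\begin{proof}
Choose $o\in k^2$ at which $f$ is defined and nonzero. The form $\langle1,-a_0,-a_0\rangle$ is isotropic at the finite places and positive definite at the real places. By the Hasse--Minkowski theorem and weak approximation, we may write $f(o)=h_0^2-a_0(u_1^2+u_2^2)$ in $k$, with $h_0$ as small as we wish at all real places. Set:
\[h:=c\,\frac{f}{1+f},\quad\text{where } c:=h_0\,\frac{1+f(o)}{f(o)}.\]
We may assume that $|c|<1$ at all real places. Then $f-h^2$ is nonnegative, and $-(f-h^2)(o)=a_0(u_1^2+u_2^2)$ is a norm at all finite places. By Theorem \ref{six}, $f-h^2$ is a sum of six squares.
\end{proof}

\begin{prop}
There is a polynomial in $k[x,y]$ that is positive at all real places and that is not a sum of six squares in $K$.
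\end{prop}

\begin{proof}
Choose an integer $c$ of $k$ that is negative at exactly one real place, and let $S$ be the set of places dividing $2c$. Choose $\lambda\in k^*$ that has the same signs as $c$ and is a norm at the places of $S$. Finally, let $b$ be a large positive integer such that $|\lambda b|_v<|8|_v$ for $v\in S$. Set:
\[t:=\lambda(x^2+y^2+b)\quad\text{and}\quad f:=t\,(ct^2-1).\]
The polynomial $f$ is positive at all real places. Geometrically, its zero locus in $\bP^2$ consists of three smooth conics that only meet at the two conjugate points $[1:\pm i:0]$. The exceptional curves needed to separate them come in conjugate pairs, so $\varepsilon(f)=1$.

If $f$ were a sum of six squares, there would exist $l$ and $o$ as in Theorem \ref{six}. We still denote by $x$, $y$ and $t$ the values of these functions at $o$. At every finite place $u$ of $l$, one has $[t]=[1-ct^2]$ in $\Br(l_u)$. We claim that this class vanishes.

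Suppose that $u$ is not above $S$, so that elements of even valuation are norms. If the valuation of $t$ is odd, that of $1-ct^2$ is even, and the claim follows.

Suppose that $u$ is above $S$. If $|t|<|2|$, then $1-ct^2$ is a square. Otherwise, $|\lambda b/t|<|4|$, so $1-\lambda b/t=\lambda(x^2+y^2)/t$ is a nonzero square, and $t$ is a norm. This proves the claim.

On the other hand, $t$ has the signs of $\lambda$. As $[l:k]$ is odd, it is negative at an odd number of real places of $l$. This contradicts the reciprocity law for $[t]\in\Br(l)$.
\end{proof}

The same proof applies to (\ref{example}), with $c=\sqrt2$, $\lambda=1+2\sqrt2$ and $b=8$. Indeed, $\lambda$ is a norm at the dyadic place because its field norm $-7$ is a square in $\Q_2$, and one distinguishes the cases $|t|\leq|2|$ and $|t|>|2|$.

\end{document}
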